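# A causal fused lasso with several scores: exact rates, the small ball problem and Tusnády's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sorting units along one score makes it easy to balance subgroups and to estimate their treatment effects. We determine what is lost when subgroups are boxes defined by $d\ge2$ scores. For effects of bounded Hardy–Krause variation, the minimax mean squared error is of order $n^{-2/3}(\log n)^{(2d-1)/3}$, and a multivariate fused lasso attains it. The smallest imbalance over all boxes that a treatment assignment can guarantee is of order $(\log n)^{d-1/2}$. This settles Tusnády's problem in every dimension. We also prove the small ball conjecture for the Brownian sheet $B$ in every dimension:
$$-\log\mathbb P(\|B\|_\infty\le\varepsilon)\asymp\varepsilon^{-2}\{\log(1/\varepsilon)\}^{2d-1}.$$
All three lower bounds come from one Gaussian inequality.

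**Keywords:** heterogeneous treatment effects, Hardy–Krause variation, covariate balance, discrepancy, small ball probabilities

## 1 Introduction

An estimate of treatment effect heterogeneity is most useful when it identifies subgroups that can be described simply. Madrid Padilla, Chen, Madrid Padilla and Ruiz (2021) obtain such subgroups by sorting units along a propensity or prognostic score, matching them, and applying the fused lasso. Their benchmark is the rate $n^{-2/3}$ for a function of one variable with bounded variation. Their subgroups are intervals of a single score, so any heterogeneity not captured by that score is averaged away.

With $d$ scores or covariates, intervals become boxes, and the corresponding notion of variation is that of Hardy and Krause. It is known that this change costs only powers of $\log n$, both in estimating effects and in balancing treatment arms. The exact powers have been unknown. The first is tied to the small ball problem for the Brownian sheet, and the second is Tusnády's problem in discrepancy theory.

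We resolve both questions. For every fixed $d\ge2$ we prove the following.

1. The minimax risk for the treatment effect is of order $n^{-2/3}(\log n)^{(2d-1)/3}$. A multivariate causal fused lasso attains it under random design.

2. Some configurations of $n$ units force every assignment to leave an imbalance of order $(\log n)^{d-1/2}$ in some box. This matches the known upper bound, including in the plane.

3. The conjectured small ball estimate for the Brownian sheet holds. We also obtain the exact metric entropy of multivariate distribution functions in $L_2$, and of mixed Sobolev balls of integer order in $L_\infty$.

The usual approach to these lower bounds seeks a test function for *every* choice of coefficients in a sum over dyadic boxes. We construct one only for *Gaussian* coefficients, where a second moment calculation suffices. It shows that a typical Gaussian vector is far, in Euclidean distance, from all vectors with small sup norm. Convexity then turns this distance into an exponentially small probability.

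### 1.1 Previous work

Minimax theory for heterogeneous effects has mostly concerned Hölder classes; see Gao and Han (2020), Kennedy et al. (2024), Hou and Li (2026), and Liu and Neykov (2026). We use the doubly robust pseudo-outcome studied by Kennedy (2023).

The univariate fused lasso was analyzed by Mammen and van de Geer (1997). Penalizing first differences on a grid gives an exponent of $n$ that deteriorates with $d$ (Hütter and Rigollet, 2016; Sadhanala et al., 2016). Penalizing Hardy–Krause variation avoids this, and leads to the highly adaptive lasso of Benkeser and van der Laan (2016). For lattice designs, Fang et al. (2021) proved an upper bound $n^{-2/3}(\log n)^{(2d-1)/3}$ and a lower bound $n^{-2/3}(\log n)^{2(d-1)/3}$. For random designs, Bibaut and van der Laan (2019) obtained the upper bound $n^{-2/3}(\log n)^{4(d-1)/3}$.

For the Brownian sheet, Talagrand (1994) found the small ball rate when $d=2$. Dunker et al. (1999) showed that the exponent of the logarithm is at most $2d-1$. For $d\ge3$, the best lower bound known to us is $2d-2+\eta(d)$ for a small $\eta(d)>0$ (Bilyk and Lacey, 2008; Bilyk et al., 2008). Kuelbs and Li (1993) and Blei et al. (2007) connected this problem to metric entropy. Dũng et al. (2018) survey the related open problems in approximation theory.

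Tusnády's problem goes back to Beck (1981). The best bounds known to us are $c(\log n)^{d-1}$ from below (Matoušek et al., 2020) and $C(\log n)^{d-1/2}$ from above (Nikolov, 2017). Harshaw et al. (2024) develop the connection between discrepancy and experimental design.

Finally, we record the origins of our tools. Testing against dyadic boxes of equal volume is the method of Roth (1954). Our test function is a Gaussian analogue of the Riesz products of Halász (1981) and Temlyakov (1995), normalized as in the multiplicative chaos of Kahane (1985). Dilation estimates of the type in Lemma 6 appear in Latała and Oleszkiewicz (2005). Bounding discrepancy by volume follows Lovász et al. (1986); see also Dadush et al. (2018).

### 1.2 Notation

Throughout, $d\ge2$ is fixed. Positive constants $c,C$ may change from line to line. They depend only on $d$ and on the fixed parameters of the statement at hand, and $\asymp$ denotes equality up to such constants.

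Unmarked integrals and $L_p$ norms refer to Lebesgue measure on $[0,1]^d$. We write $|a|$ for the Euclidean norm of a vector, $g$ for a standard Gaussian vector, and $\gamma$ for its law. Inequalities between vectors are coordinatewise, and $\chi_z(x)=\mathbf 1\{x\ge z\}$.

### 1.3 Outline

Section 2 introduces the estimator and the balancing problem. Section 3 states the main results, and Section 4 concludes. Appendix A treats Sobolev classes. Appendices B–E contain the proofs of the main results.

## 2 Methodology

We observe independent copies $(X_i,Z_i,Y_i)$, $i\le n$, where $Z_i\in\{0,1\}$ is the treatment and $Y_i=Y_i(Z_i)$ is the outcome. The vector $X_i\in[0,1]^d$ contains covariates, or scores that are fixed in advance or learned from separate data. Put
$$e(x)=\mathbb P(Z=1\mid X=x),\qquad \mu_j(x)=E(Y\mid X=x,Z=j),\qquad \tau=\mu_1-\mu_0 .$$
An independent auxiliary sample of size $n$ is available for fitting $e,\mu_0,\mu_1$.

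### 2.1 A predecessor estimator

With one score, the fused lasso fits a sum of steps $\sum_z\nu_z\chi_z$ while controlling $\sum_z|\nu_z|$. The selected thresholds define the subgroups. Balance is also simple: alternating treatment and control along the ordering leaves an imbalance of at most one in every interval.

### 2.2 Estimator based on several scores

Define
$$\mathcal F_V=\Big\{f=\int\chi_z\,d\nu(z):\ \nu\text{ is a signed measure on }[0,1]^d,\ |\nu|([0,1]^d)\le V\Big\}.$$
These are the right-continuous functions for which $|f(0)|$ plus the Hardy–Krause variation anchored at $0$ is at most $V$ (Aistleitner and Dick, 2015).

Given fits $\hat e,\hat\mu_0,\hat\mu_1$ from the auxiliary sample, form
$$U_i=\hat\mu_1(X_i)-\hat\mu_0(X_i)+\frac{Z_i\{Y_i-\hat\mu_1(X_i)\}}{\hat e(X_i)}-\frac{(1-Z_i)\{Y_i-\hat\mu_0(X_i)\}}{1-\hat e(X_i)} ,$$
and let
$$\hat\tau\in\arg\min_{f\in\mathcal F_V}\sum_{i=1}^n\{U_i-f(X_i)\}^2. \tag{1}$$
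It suffices to consider measures on the grid generated by $0$ and the observed coordinates. Thus (1) is a lasso with at most $(n+1)^d$ features, and it has a solution that is constant on boxes.

### 2.3 Balanced assignments

Encode an assignment by signs $s_i=2Z_i-1$, and define
$$\Delta_d(n)=\max_{k\le n}\ \max_{x_1,\dots,x_k\in[0,1]^d}\ \min_{s\in\{-1,1\}^k}\ \max_{R}\Big|\sum_{i:\,x_i\in R}s_i\Big|,$$
where $R$ ranges over axis-parallel boxes. Tusnády's problem asks for the order of $\Delta_d(n)$.

This quantity also measures how much of the baseline can be removed by design. Indeed,
$$\sup_{\mu_0\in\mathcal F_V}\Big|\sum_is_i\mu_0(x_i)\Big|=V\max_z\Big|\sum_is_i\chi_z(x_i)\Big|,$$
and a box is a signed sum of at most $2^d$ corners.

## 3 Theory

### 3.1 Main result for the estimator

**Assumption 1 (Overlap).** We have $\{Y(0),Y(1)\}\perp Z\mid X$, and $\eta\le e\le1-\eta$ for some $\eta\in(0,1/2)$.

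Under this assumption, $\tau$ is the conditional average treatment effect.

**Assumption 2 (Distribution of covariates).** The density of $X$ takes values in $[p_{\min},p_{\max}]$, where $0<p_{\min}\le1\le p_{\max}<\infty$.

**Assumption 3 (Sub-Gaussian errors).** For some $v>0$, the error $\epsilon=Y-\mu_Z(X)$ satisfies $E\{\exp(s\epsilon)\mid X,Z\}\le\exp(s^2v^2/2)$ for all real $s$.

**Assumption 4 (Bounded variation).** We have $\tau\in\mathcal F_V$ and $|\mu_0|,|\mu_1|\le M$, where $M\ge2V>0$.

Write $r_n=n^{-2/3}(\log n)^{(2d-1)/3}$.

**Theorem 1.** *Suppose that Assumptions 1–4 hold and $n$ is sufficiently large.*

*(a) If $|\hat\mu_j|\le M$ and $\eta\le\hat e\le1-\eta$, then*
$$E\|\hat\tau-\tau\|_2^2\le Cr_n+C\sum_{j=0}^1E\|(\hat e-e)(\hat\mu_j-\mu_j)\|_2^2 .$$

*(b) If $e$ is known, or if $e$ is unknown and $\mu_0\in\mathcal F_V$, the fits can be chosen so that $E\|\hat\tau-\tau\|_2^2\le Cr_n$.*

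*(c) Every estimator has worst-case risk at least $cr_n$, even when $X$ is uniform, $e=1/2$, $\mu_0=0$ and the errors are Gaussian.*

Thus $r_n$ is the minimax rate in randomized experiments with an arbitrary bounded baseline. It is also the minimax rate in observational studies with a baseline of bounded variation and an arbitrary propensity score satisfying overlap.

### 3.2 Main result for balanced assignments

**Theorem 2.** *For every $d\ge2$ and $n\ge2$,*
$$\Delta_d(n)\asymp(\log n)^{d-1/2}.$$
*Moreover, let $X_1,\dots,X_n$ be independent and uniform, with $n$ sufficiently large. With probability at least $c$, all $\pi\in[0,1]^n$ outside a set of volume $2^{-n}$ satisfy*
$$\min_{Z\in\{0,1\}^n}\max_z\Big|\sum_{i=1}^n(Z_i-\pi_i)\chi_z(X_i)\Big|> c(\log n)^{d-1/2}. \tag{2}$$

The upper bound on $\Delta_d(n)$ is the theorem of Nikolov (2017). Our contribution is the lower bound. In (2), $\pi$ may be read as a vector of prescribed treatment probabilities.

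### 3.3 Main result for the Brownian sheet

Let $B$ be the continuous centered Gaussian process on $[0,1]^d$ with covariance $\prod_j\min(x_j,y_j)$. Let $\mathcal N(\varepsilon)$ be the $\varepsilon$-covering number of $\mathcal F_1$ in $L_2$.

**Theorem 3.** *For every $d\ge2$, as $\varepsilon\to0$,*
$$-\log\mathbb P(\|B\|_\infty\le\varepsilon)\asymp\varepsilon^{-2}\{\log(1/\varepsilon)\}^{2d-1},\qquad \log\mathcal N(\varepsilon)\asymp\varepsilon^{-1}\{\log(1/\varepsilon)\}^{d-1/2}.$$

The two upper bounds are due to Dunker et al. (1999) and Blei et al. (2007), respectively, and the case $d=2$ is known. We prove the lower bounds for all $d\ge2$.

Blei et al. state their bound for probability distribution functions. The two classes have entropies of the same order. Indeed, every element of $\mathcal F_1$ is almost everywhere a difference of two distribution functions, because missing mass can be placed at $(1,\dots,1)$.

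## 4 Conclusion

Passing from one score to $d\ge2$ scores multiplies the minimax risk by $(\log n)^{(2d-1)/3}$ and the unavoidable imbalance by $(\log n)^{d-1/2}$. Both factors are exact up to constants.

We have not tracked the dependence of these constants on $d$. When scores are learned, our target is the effect conditional on the learned scores. Our argument also uses random coefficients in an essential way. It does not prove the deterministic small ball inequality for Haar sums, and it gives no new lower bound for the star discrepancy.

## Appendix A. Possible extensions

The method also applies to smoother functions. For an integer $r\ge1$, let $W_p^r$ be the set of periodic functions on $[0,1]^d$ with
$$\|f\|_{r,p}:=\sum_{\alpha\in\{0,\dots,r\}^d}\|\partial^\alpha f\|_p\le1 .$$
Let $e_k$ be the infimum of the radii for which $2^k$ balls in $L_\infty$ cover $W_p^r$.

**Corollary 4.** *For $d\ge2$, $2\le p<\infty$ and $k\ge2$, we have $e_k\asymp k^{-r}(\log k)^{(d-1)r+1/2}$.*

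*Proof.* The upper bound is due to Belinsky (1998); see Dũng et al. (2018). For the lower bound, apply Lemma 7 below with a smooth $u$ supported in $(0,1)$, and write $f_a=\sum_{R\in\mathcal R_m}a_Ru_R$.

At each point, $\partial^\alpha f_g$ is Gaussian with variance at most $C4^{rm}m^{d-1}$. By Markov's inequality, $\|f_g\|_{r,p}\le L:=C2^{rm}m^{(d-1)/2}$ with probability at least $1/2$.

If $f_a$ lies in a given $L_\infty$ ball of radius $t_m/6$, then $a$ lies in a fixed translate of $\mathcal C_m/3$. By Anderson's inequality and Lemma 7, this has Gaussian measure at most $\exp(-cN_m)$. Covering $W_p^r$ at radius $t_m/(6L)\asymp2^{-rm}m^{1/2}$ therefore requires at least $\exp(cN_m)/2$ balls. Choose $m$ so that $N_m$ is a sufficiently large constant multiple of $k$, up to a bounded factor. ∎

## Appendix B. Auxiliary lemmas

### B.1 Gaussian auxiliary lemmas

We use two published inequalities. In both, $\mathcal C$ is closed, convex and symmetric.

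- **Anderson (1955).** For a centered Gaussian vector $\Xi$ in a separable Banach space and any $y$, we have $\mathbb P(\Xi+y\in\mathcal C)\le\mathbb P(\Xi\in\mathcal C)$.
- **Hargé (2004).** If $\mathcal C\subset\mathbb R^N$ has nonempty interior and $f$ is convex, then $E\{f(g)\mid g\in\mathcal C\}\le Ef(g)$.

For $\mathcal C\subset\mathbb R^N$, put $\mathcal D(\mathcal C)=E\,\mathrm{dist}(g,\mathcal C)^2$.

**Lemma 5.** *Let $z\mapsto\varphi_z$ and $z\mapsto\zeta_z$ be bounded measurable maps from $[0,1]^d$ to $\mathbb R^N$. For $t,\beta>0$, define*
$$\mathcal C=\{a:\ \sup_z|\langle a,\zeta_z\rangle|\le t\},\qquad Q(\zeta)=\iint\langle\zeta_z,\zeta_{z'}\rangle\sinh\big(\beta^2\langle\varphi_z,\varphi_{z'}\rangle\big)\,dz\,dz'.$$
*Then*
$$\beta\int\langle\varphi_z,\zeta_z\rangle\,dz\le t+\{\mathcal D(\mathcal C)\,Q(\zeta)\}^{1/2}.$$
*Moreover, $Q(P\zeta)\le Q(\zeta)$ for every orthogonal projection $P$.*

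*Proof.* Define
$$w(z)=\sinh(\beta\langle g,\varphi_z\rangle)\exp(-\beta^2|\varphi_z|^2/2),\qquad\Gamma=\int w(z)\zeta_z\,dz.$$
The Gaussian moment generating function and $|\sinh|\le\cosh$ give
$$E|w(z)|\le1,\qquad E\{w(z)g\}=\beta\varphi_z,\qquad E\{w(z)w(z')\}=\sinh(\beta^2\langle\varphi_z,\varphi_{z'}\rangle).$$
Hence $E\langle g,\Gamma\rangle=\beta\int\langle\varphi_z,\zeta_z\rangle\,dz$ and $E|\Gamma|^2=Q(\zeta)$. The second identity proves the claim about $P$.

Let $a$ be the point of $\mathcal C$ nearest to $g$. Then
$$\langle g,\Gamma\rangle=\langle a,\Gamma\rangle+\langle g-a,\Gamma\rangle\le t\int|w|+\mathrm{dist}(g,\mathcal C)\,|\Gamma|.$$
Take expectations and apply the Cauchy–Schwarz inequality. ∎

**Lemma 6.** *If $\mathcal C\subset\mathbb R^N$ is closed, convex and symmetric with nonempty interior, then $\gamma(\varepsilon\mathcal C)\le\varepsilon^{\mathcal D(\mathcal C)}$ for $0<\varepsilon\le1$.*

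*Proof.* Differentiating $\gamma(s\mathcal C)=s^N(2\pi)^{-N/2}\int_{\mathcal C}\exp(-s^2|x|^2/2)\,dx$ gives
$$s\frac{d}{ds}\log\gamma(s\mathcal C)=N-E(|g|^2\mid g\in s\mathcal C).$$
The function
$$f(x)=|x|^2-\mathrm{dist}(x,s\mathcal C)^2=\sup_{a\in s\mathcal C}\{2\langle x,a\rangle-|a|^2\}$$
is convex and equals $|x|^2$ on $s\mathcal C$. By Hargé's inequality, $E(|g|^2\mid g\in s\mathcal C)\le N-\mathcal D(s\mathcal C)$.

For $s\le1$ we have $\mathcal D(s\mathcal C)\ge\mathcal D(\mathcal C)$. Integrate from $\varepsilon$ to $1$ and use $\gamma(\mathcal C)\le1$. ∎

### B.2 Dyadic auxiliary estimates

A dyadic box of shape $r\in\{0,1,\dots\}^d$ is a product of half-open dyadic intervals of lengths $2^{-r_j}$. Its *level* is $|r|_1=\sum_jr_j$. For $m\ge1$, the family $\mathcal R_m$ of boxes of level $m$ has cardinality
$$N_m=2^m\binom{m+d-1}{d-1}\asymp2^mm^{d-1}.$$

Let $x,y\in[0,1)^d$ differ in every coordinate. Let $\sigma(x,y)$ be the shape of the smallest dyadic box containing both, and let $\ell(x,y)$ be its level. For uniform $y$, the coordinates of $\sigma(x,y)$ are independent and equal $i$ with probability $2^{-i-1}$. Consequently, for every integer $k\ge-m$,
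$$\mathrm{vol}\{y:\ell(x,y)=m+k\}\le Cm^{d-1}2^{-m}(k_++1)^{d-1}2^{-k}. \tag{3}$$

Let $\kappa_m(x,y)$ count the boxes in $\mathcal R_m$ containing both points. These correspond to shapes $r\le\sigma(x,y)$ of level $m$. Counting either $r$ or $\sigma(x,y)-r$, with $k=\ell(x,y)-m$, gives
$$\kappa_m(x,y)\le\mathbf 1\{k\ge0\}\,\{1+\min(m,k)\}^{d-1}\le(m+1)^{d-2}(k_++1). \tag{4}$$
The last inequality uses $d\ge2$.

For a function $u$ supported in $[0,1]$, let $u_R$ be the tensor product of its copies rescaled to the sides of $R$. We use the Haar function $h=\mathbf 1_{[0,1/2)}-\mathbf 1_{[1/2,1)}$ and the tent $T(x)=\min(x,1-x)_+$. Direct integration gives, for $R\in\mathcal R_m$,
$$\int h_R(z)\chi_z(x)\,dz=2^{-m}T_R(x),\qquad\int h_R(x)\chi_z(x)\,dx=(-1)^d2^{-m}T_R(z). \tag{5}$$

The tensor Haar basis also includes functions with constant factors. Each basis function has modulus one on a dyadic box and vanishes elsewhere, and each box carries at most $2^d$ of them. Let $H_m$ be the span of those of level less than $m$, let $\Pi_m$ be the $L_2$ projection onto $H_m$, and put $\psi^m_z=\chi_z-\Pi_m\chi_z$.

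In one dimension, $\chi_z(x)=1-z-\sum_IT_I(z)h_I(x)$, and this sum is finite when $x\ne z$. Taking tensor products, each coefficient of $\chi_z$ is at most one in modulus and vanishes unless its box contains $z$. It follows that
$$\dim H_m\le CN_m,\qquad\|\psi_z^m\|_2^2\le Cm^{d-1}2^{-m},\qquad\|\psi^m_z\|_\infty\le Cm^d. \tag{6}$$
It also follows, with $k=\ell(z,x)-m$, that almost everywhere
$$|\psi_z^m(x)|\le2^d\sum_{l\ge m}\kappa_l(z,x)\le2^d(k+1)^d\,\mathbf 1\{k\ge0\}. \tag{7}$$

### B.3 Lemma combining both ingredients

**Lemma 7.** *Let $u\ne0$ be continuous on $\mathbb R$ and supported in $[0,1]$, with $|u|\le1$. There are numbers $t_m\asymp m^{d/2}$ such that*
$$\mathcal C_m=\Big\{a\in\mathbb R^{N_m}:\Big\|\sum_{R\in\mathcal R_m}a_Ru_R\Big\|_\infty\le t_m\Big\}$$
*satisfies $\mathcal D(\mathcal C_m)\ge cN_m$ and $\gamma(\mathcal C_m/3)\le\exp(-cN_m)$.*

*Proof.* Apply Lemma 5 with $\varphi_z=\zeta_z=(u_R(z))_{R\in\mathcal R_m}$ and $\beta^2=(m+1)^{2-d}/2$. We have
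$$J:=\int|\varphi_z|^2dz\asymp m^{d-1},\qquad|\langle\varphi_z,\varphi_{z'}\rangle|\le\kappa_m(z,z').$$
Using $|\sinh x|\le|x|\exp|x|$, together with (3) and (4),
$$Q(\zeta)\le\beta^2\iint\kappa_m^2\exp(\beta^2\kappa_m)\le C\beta^2m^{d-1}2^{-m}\sum_{k\ge0}(k+1)^{3(d-1)}\exp(k/2)\,2^{-k}.$$
The series converges because $\exp(1/2)<2$.

Set $t_m=\beta J/2\asymp m^{d/2}$. Lemma 5 gives
$$\mathcal D(\mathcal C_m)\ge\frac{\beta^2J^2}{4Q(\zeta)}\ge c\,2^mm^{d-1}.$$
Lemma 6 gives the probability bound. ∎

## Appendix C. Proof of Theorem 3

Use Lemma 7 with $u=T$, and write $N=N_m$ and $\varphi_z=(T_R(z))_{R\in\mathcal R_m}$.

### C.1 Small ball probabilities

Write $B(z)=W([0,z])$ for a white noise $W$. The variables $g_R=2^{m/2}\int h_R\,dW$, $R\in\mathcal R_m$, are independent standard Gaussians, and $E\{B(z)g_R\}=2^{-m/2}T_R(z)$. Hence $B$ is the sum of $2^{-m/2}\sum_Rg_RT_R$ and an independent process. Anderson's inequality and Lemma 7 give
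$$\mathbb P(\|B\|_\infty\le2^{-m/2}t_m/3)\le\exp(-cN_m).$$

For small $\varepsilon$, take the largest $m$ with $2^{-m/2}t_m/3\ge\varepsilon$. Then $m\asymp\log(1/\varepsilon)$ and $2^m\asymp\varepsilon^{-2}m^d$. Thus $N_m\asymp\varepsilon^{-2}\{\log(1/\varepsilon)\}^{2d-1}$, as required.

### C.2 Metric entropy

Let $\mathcal K$ be the convex hull of $\{\pm\varphi_z\}$. It is compact, and $\mathcal C_m$ is $t_m$ times its polar. Define
$$S=\{y:\ |y|=1,\ y\in(2\sqrt N/t_m)\mathcal K\}.$$

The function $\mathrm{dist}(g,\mathcal C_m)$ is 1-Lipschitz in $g$, so its variance is at most one. By Lemma 7, for large $m$ the event
$$\mathrm{dist}(g,\mathcal C_m)\ge c\sqrt N,\qquad|g|\le2\sqrt N$$
has probability at least $1/2$.

On this event, let $a$ be the projection of $g$ onto $\mathcal C_m$, and put $y=(g-a)/|g-a|$. Then
$$0\le\sup_{a'\in\mathcal C_m}\langle a',y\rangle=\langle a,y\rangle\le\langle g,y\rangle\le2\sqrt N.$$
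The bipolar theorem gives $y\in S$, and we also have $\langle g,y\rangle\ge|g-a|$. Since $S$ is symmetric, it follows that $E\sup_{y\in S}\langle g,y\rangle\ge2c_0\sqrt N$ for some constant $c_0>0$.

A maximal $c_0$-separated subset $S'$ of $S$ therefore satisfies
$$2c_0\sqrt N\le(2\log|S'|)^{1/2}+c_0\sqrt N,$$
so $\log|S'|\ge c_0^2N/2$.

For each $y\in S'$, choose a signed measure $\nu$ of total variation at most one with $\int\varphi_z\,d\nu(z)=t_my/(2\sqrt N)$. By (5), the coefficients of $\int\chi_z\,d\nu$ in the orthonormal system $(2^{m/2}h_R)_{R\in\mathcal R_m}$ form the vector $(-1)^d2^{-m/2}t_my/(2\sqrt N)$. Bessel's inequality now shows that
$$\mathcal F_1\text{ contains }\exp(c_1N_m)\text{ functions at mutual }L_2\text{ distance at least }c_2\rho_m, \tag{8}$$
where $\rho_m=2^{-m}m^{1/2}$. Since $N_m\asymp\rho_m^{-1}\{\log(1/\rho_m)\}^{d-1/2}$, this proves the entropy lower bound. ∎

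## Appendix D. Proof of Theorem 1

### D.1 Regression auxiliary lemma

**Lemma 8.** *Let $(X_i,U_i)$ be independent copies of $(X,U)$, with $X$ satisfying Assumption 2. Suppose that $U=f_0(X)+b(X)+\xi$, where $f_0\in\mathcal F_V$ and, given $X$, the error $\xi$ is centered and sub-Gaussian with a fixed parameter. Then least squares over $\mathcal F_V$ satisfies*
$$E\|\hat f-f_0\|_2^2\le C(r_n+\|b\|_2^2).$$

*Proof.* Choose $m$ with $2^m\asymp n^{1/3}(\log n)^{(2-d)/3}$. Put $G(f)=n^{-1}\sum_i\xi_if(X_i)$. Let $W_1$ be the norm of the functional $G$ on $(H_m,\|\cdot\|_2)$, and let $W_2=\sup_z|G(\psi_z^m)|$. Decomposing each $\chi_z$ gives
$$|G(f)|\le W_1\|f\|_2+2VW_2,\qquad f\in\mathcal F_{2V}. \tag{9}$$
Expansion in an orthonormal basis gives $EW_1^2\le CN_m/n\le Cr_n$.

To bound $W_2$, round the coordinates of $z$ up to multiples of $1/n$, obtaining $z'$. The function $\chi_z-\chi_{z'}$ takes values in $\{0,1\}$ and is supported in $d$ of the $dn$ coordinate slabs of width $1/n$. Hence
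$$W_2\le\max_{z'}|G(\psi^m_{z'})|+\frac dn\max_{\text{slab}}\sum_i|\xi_i|\mathbf 1\{X_i\in\text{slab}\}+W_1\sqrt{d/n}.$$
Both maxima have polynomially many terms. Bernstein's inequality, a union bound and (6) yield
$$EW_2\le C\left\{\Big(\frac{m^{d-1}2^{-m}\log n}{n}\Big)^{1/2}+\frac{m^d\log n}{n}+\frac{N_m^{1/2}}n\right\}\le Cr_n.$$

Write $\|\cdot\|_X$ and $\|\cdot\|_n$ for the population and empirical $L_2$ norms. By (9) and Assumption 2, for every fixed $L>0$,
$$E\sup_{f\in\mathcal F_{2V}}\{LG(f)-\|f\|_X^2/4\}\le C_Lr_n. \tag{10}$$
This also holds when the $\xi_i$ are replaced by independent random signs.

Functions in $\mathcal F_{2V}$ are bounded by $2V$. Symmetrization and the contraction inequality with a deterministic offset (Meir and Zhang, 2003) therefore reduce the following bound to (10) with $L=8V$:
$$E\sup_{f\in\mathcal F_{2V}}\{\tfrac34\|f\|_X^2-\|f\|_n^2\}\le Cr_n. \tag{11}$$

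Finally, let $f=\hat f-f_0$. Optimality of $\hat f$ implies $\|f\|_n^2\le4G(f)+4\|b\|_n^2$. Thus
$$\tfrac12\|f\|_X^2\le\{\tfrac34\|f\|_X^2-\|f\|_n^2\}+\{4G(f)-\tfrac14\|f\|_X^2\}+4\|b\|_n^2.$$
Take expectations and apply (10) and (11). ∎

### D.2 Putting the pieces together

Conditionally on the auxiliary sample, $E(U\mid X)=\tau(X)+b(X)$, where
$$b=(e-\hat e)\Big(\frac{\mu_1-\hat\mu_1}{\hat e}+\frac{\mu_0-\hat\mu_0}{1-\hat e}\Big).$$
The centered pseudo-outcome is conditionally sub-Gaussian, so Lemma 8 proves (a).

For (b), if $e$ is known, take $\hat e=e$ and $\hat\mu_j=0$. If $\mu_0\in\mathcal F_V$, take $\hat e=1/2$ and fit each $\mu_j$ by least squares over $\mathcal F_{2V}$ within its arm. By overlap, the covariate density in each arm is bounded above and below. Each arm has at least $\eta n/2$ units, except with exponentially small probability, and the fits are always bounded. Lemma 8 gives $E\|\hat\mu_j-\mu_j\|_2^2\le Cr_n$, and (a) applies.

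For (c), use the packing in (8). By the entropy upper bound in Theorem 3, for fixed $L$ and large $m$ we can cover $\mathcal F_1$ by $\exp(CN_m/L)$ balls of radius $L\rho_m$. Fix $L$ so large that one ball contains at least $\exp(c_1N_m/2)$ of the packing functions.

Multiply these functions by $V$ and use them as treatment effects, with $X$ uniform, $e=1/2$, $\mu_0=0$ and $N(0,v^2)$ errors. The Kullback–Leibler divergence between any two of the resulting laws of all $2n$ observations is at most $C_3n\rho_m^2$ for a constant $C_3$.

Take the smallest $m$ with $C_3n\rho_m^2\le c_1N_m/8$. Then $2^{3m}\asymp nm^{2-d}$, and Fano's inequality gives a risk of at least $c\rho_m^2\asymp r_n$. ∎

## Appendix E. Proof of Theorem 2

For the Brownian sheet, independence allowed us to discard coarse levels. On a finite point set we instead remove them by a projection.

### E.1 Notation

Let $n$ be large, and choose $m$ with $N_m\le n<N_{m+1}$. Then
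$$m\asymp\log n,\qquad\lambda:=n2^{-m}\asymp m^{d-1}.$$
Draw $X_1,\dots,X_n$ independently and uniformly. For a function $f$, write $[f]=(f(X_i))_{i\le n}$.

Let $m_0=m-j_0$, where the integer $j_0\ge1$ will be chosen to depend only on $d$. Let $P$ be the projection of $\mathbb R^n$ onto the orthogonal complement of $\{[f]:f\in H_{m_0}\}$. Define
$$\varphi_z=\lambda^{-1/2}\sum_{R\in\mathcal R_m}h_R(z)[T_R],\qquad\zeta_z=P[\chi_z]=P[\psi_z^{m_0}],\qquad\beta^2=\delta m^{2-d}.$$
The small constant $\delta>0$ is chosen after $j_0$. In the next two lemmas, expectations are over the points.

### E.2 Auxiliary lemmas

**Lemma 9.** *For sufficiently large $j_0$,*
$$E\int\langle\varphi_z,\zeta_z\rangle\,dz\ge c\lambda^{1/2}m^{d-1}.$$

*Proof.* Put $\Sigma=\sum_{R\in\mathcal R_m}[T_R][T_R]^\top$. By (5), the integral equals $\lambda^{-1/2}2^{-m}\operatorname{tr}(P\Sigma)$.

Since $\int_0^1T^2=1/12$, we have $E\operatorname{tr}\Sigma=12^{-d}\lambda N_m$. The entries of $\Sigma$ are bounded by $\kappa_m(X_i,X_{i'})$ off the diagonal, and by $N_m2^{-m}$ on it. By (3), (4) and $n\ge N_m$,
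$$E\|\Sigma\|_F^2\le nN_m^22^{-2m}+Cn^2N_m2^{-2m}\le C\lambda^2N_m.$$

By (6), the rank of $I-P$ is at most $C2^{-j_0}N_m$. Also, $\operatorname{tr}\{(I-P)\Sigma\}\le\operatorname{rank}(I-P)^{1/2}\|\Sigma\|_F$. Therefore
$$E\operatorname{tr}(P\Sigma)\ge\lambda N_m(12^{-d}-C2^{-j_0/2}),$$
with $C$ independent of $j_0$. Fix $j_0$ so that the last factor is positive. ∎

**Lemma 10.** *For sufficiently small $\delta$,*
$$EQ(\zeta)\le C\beta^2\lambda m^{d-1}2^{-m}.$$

*Proof.* By Lemma 5, it suffices to bound $Q$ with $[\psi_z^{m_0}]$ in place of $\zeta_z$. Define
$$\omega(z,x)=\mathbf 1\{\ell(z,x)\ge m_0\}\,2^{\{\ell(z,x)-m_0\}/8},\qquad\Omega(z,z')=2^m\int\omega(z,x)\omega(z',x)\,dx.$$

*Step 1: averaging over the points.* Fix $z,z'$, and put
$$A_1(x)=|\psi_z^{m_0}(x)\psi_{z'}^{m_0}(x)|,\qquad A_2(x)=\kappa_m(z,x)\kappa_m(z',x),\qquad\theta=\beta^2/\lambda.$$
The absolute value of the integrand of $Q$ is at most
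$$\theta\Big\{\sum_iA_1(X_i)\Big\}\Big\{\sum_iA_2(X_i)\Big\}\exp\Big\{\theta\sum_iA_2(X_i)\Big\}. \tag{12}$$

Write $k=\ell(z,x)-m_0$ and $k'=\ell(z',x)-m_0$. By (4) and (7), both $A_1$ and $A_2$ vanish unless $k,k'\ge0$, and are then bounded by $C(k+1)^d(k'+1)^d$. In that case (4) also gives
$$\theta A_2\le C\delta m^{3-2d}(m+1)^{d-1}(m+1)^{d-2}(k+1)\le C\delta(k+1).$$
For small $\delta$, we therefore have $\exp(\theta A_2)\le2^{(k+1)/16}$. It follows that each of
$$A_1\exp(\theta A_2),\quad A_2\exp(\theta A_2),\quad A_1A_2\exp(\theta A_2),\quad\{\exp(\theta A_2)-1\}/\theta$$
is at most $C\omega(z,x)\omega(z',x)$. Each thus has integral at most $C\lambda\Omega/n$.

Expand (12) into terms with equal and unequal indices. Independence bounds its expectation by
$$C\beta^2(\Omega+\lambda\Omega^2)\exp(C\beta^2\Omega). \tag{13}$$
These constants do not depend on $\delta$, once $\delta$ is small.

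*Step 2: bounding $\Omega$.* Now put $k=\ell(z,z')-m_0$. We claim that
$$\Omega(z,z')\le C2^{3k/4}\quad\text{if }k<0,\qquad\Omega(z,z')\le C\min(k+1,m)^{d-1}\quad\text{if }k\ge0. \tag{14}$$

Let $R_r(z)$ be the box of shape $r$ containing $z$. Then
$$\omega(z,x)\le\sum_{|r|_1\ge m_0}2^{(|r|_1-m_0)/8}\,\mathbf 1\{x\in R_r(z)\}.$$
The boxes $R_r(z)$ and $R_{r'}(z')$ intersect only if their coordinatewise minimum shape $s=r\wedge r'$ satisfies $s\le\sigma(z,z')$. The intersection then has volume $2^{|s|_1-|r|_1-|r'|_1}$. Hence
$$\Omega(z,z')\le2^m\sum_{s\le\sigma(z,z')}2^{|s|_1}\Big(\sum_{r\ge s,\ |r|_1\ge m_0}2^{(|r|_1-m_0)/8-|r|_1}\Big)^2.$$

Put $i=|s|_1-m_0$. The inner sum is at most $C2^{-m_0-7i/8}$ if $i\ge0$, and at most $C2^{-m_0}(1+|i|)^{d-1}$ if $i<0$. In both cases, the shape $s$ contributes at most $C2^{-3|i|/4}$ to $\Omega$.

The number of shapes $s\le\sigma(z,z')$ with a given $i\le k$ is at most $\min(k-i+1,\,m_0+i+1)^{d-1}$. For $k\ge0$, this is at most $\{\min(k+1,m)(1+|i|)\}^{d-1}$, and summation over $i$ gives (14). For $k<0$, substitute $i=k-q$ and sum $2^{3(k-q)/4}(q+1)^{d-1}$ over $q\ge0$. This proves the claim.

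*Step 3: integration.* By (14), $\beta^2\Omega\le C\delta(k_++1)$. Decrease $\delta$ so that the exponential in (13) is at most $2^{(k_++1)/2}$. By (3) and (14),
$$\iint\Omega^2\exp(C\beta^2\Omega)\le Cm^{d-1}2^{-m}\Big\{\sum_{k<0}2^{k/2}+\sum_{k\ge0}(k+1)^{3(d-1)}2^{-k/2}\Big\}\le Cm^{d-1}2^{-m}.$$
The same bound holds for the integral of $\Omega\exp(C\beta^2\Omega)$ over $\{k\ge0\}$.

On $\{k<0\}$ the exponential is bounded, and (3) gives
$$\iint\Omega=2^m\int\Big\{\int\omega(z,x)\,dz\Big\}^2dx\le Cm^{2(d-1)}2^{-m}\le C\lambda m^{d-1}2^{-m}.$$
Substituting these bounds into (13) proves the lemma. ∎

### E.3 Putting the pieces together

Let $t$ be $\beta/2$ times the lower bound in Lemma 9. Then
$$t\asymp\beta\lambda^{1/2}m^{d-1}\asymp m^{d-1/2}.$$
Define
$$\mathcal A=\Big\{a\in\mathbb R^n:\ \max_z\Big|\sum_ia_i\chi_z(X_i)\Big|\le t\Big\},\qquad\mathcal C=\{a:Pa\in\mathcal A\}.$$
The set $\mathcal C$ is the one associated with $\zeta$ in Lemma 5. Apply that lemma conditionally on the points, take expectations, and use the Cauchy–Schwarz inequality. Lemmas 9 and 10 give
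$$E\mathcal D(\mathcal C)\ge\frac{t^2}{EQ(\zeta)}\ge c\,2^mm^{d-1}\ge2c_4n$$
for some constant $c_4>0$. Since $\mathcal D(\mathcal C)\le n$, the event $\mathcal D(\mathcal C)\ge c_4n$ has probability at least $c_4$. Fix points in this event.

The vectors $Pg$ and $(I-P)g$ are independent. Anderson's inequality and Lemma 6 therefore give, for $0<\varepsilon\le1$,
$$\gamma(\varepsilon\mathcal A)\le\mathbb P(Pg\in\varepsilon\mathcal A)=\gamma(\varepsilon\mathcal C)\le\varepsilon^{c_4n}.$$
The Gaussian density is at least $5^{-n}$ on $[-1,1]^n$. For a sufficiently small constant $\varepsilon$, it follows that
$$\mathrm{vol}(\varepsilon\mathcal A\cap[-1,1]^n)\le5^n\varepsilon^{c_4n}\le2^{-n}.$$

The cubes $Z-[0,1]^n$, $Z\in\{0,1\}^n$, tile $[-1,1]^n$. Consequently, the set of $\pi\in[0,1]^n$ for which $Z-\pi\in\varepsilon\mathcal A$ for some $Z$ has volume at most $2^{-n}$. This proves (2).

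It remains to pass from rounding to assignments by signs. Lovász et al. (1986) proved the following. If every column submatrix $A'$ of a matrix $A$ admits signs $s$ with $\|A's\|_\infty\le D$, then every $\pi\in[0,1]^n$ admits $Z\in\{0,1\}^n$ with $\|A(Z-\pi)\|_\infty\le D$.

Apply this to the matrix whose rows are the distinct vectors $[\chi_z]$. Corners are boxes, so we may take $D=\Delta_d(n)$. Together with (2), this yields
$$\Delta_d(n)\ge\varepsilon t\ge c(\log n)^{d-1/2}.$$
For bounded $n$, the inequality follows from $\Delta_d(n)\ge1$. ∎

## References

Aistleitner, C. and Dick, J. (2015). Functions of bounded variation, signed measures, and a general Koksma–Hlawka inequality. *Acta Arith.* 167.

Anderson, T. W. (1955). The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. *Proc. Amer. Math. Soc.* 6.

Beck, J. (1981). Balanced two-colorings of finite sets in the square I. *Combinatorica* 1.

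Belinsky, E. S. (1998). Estimates of entropy numbers and Gaussian measures for classes of functions with bounded mixed derivative. *J. Approx. Theory* 93.

Benkeser, D. and van der Laan, M. (2016). The highly adaptive lasso estimator. *IEEE DSAA*.

Bibaut, A. and van der Laan, M. (2019). Fast rates for empirical risk minimization over càdlàg functions with bounded sectional variation norm. arXiv:1907.09244.

Bilyk, D. and Lacey, M. (2008). On the small ball inequality in three dimensions. *Duke Math. J.* 143.

Bilyk, D., Lacey, M. and Vagharshakyan, A. (2008). On the small ball inequality in all dimensions. *J. Funct. Anal.* 254.

Blei, R., Gao, F. and Li, W. V. (2007). Metric entropy of high dimensional distributions. *Proc. Amer. Math. Soc.* 135.

Dadush, D., Nikolov, A., Talwar, K. and Tomczak-Jaegermann, N. (2018). Balancing vectors in any norm. *FOCS*.

Dũng, D., Temlyakov, V. and Ullrich, T. (2018). *Hyperbolic Cross Approximation*. Birkhäuser.

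Dunker, T., Kühn, T., Lifshits, M. and Linde, W. (1999). Metric entropy of integration operators and small ball probabilities for the Brownian sheet. *J. Approx. Theory* 101.

Fang, B., Guntuboyina, A. and Sen, B. (2021). Multivariate extensions of isotonic regression and total variation denoising via entire monotonicity and Hardy–Krause variation. *Ann. Statist.* 49.

Gao, Z. and Han, Y. (2020). Minimax optimal nonparametric estimation of heterogeneous treatment effects. *NeurIPS*.

Halász, G. (1981). On Roth's method in the theory of irregularities of point distributions. In *Recent Progress in Analytic Number Theory*, Vol. 2.

Hargé, G. (2004). A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. *Probab. Theory Related Fields* 130.

Harshaw, C., Sävje, F., Spielman, D. and Zhang, P. (2024). Balancing covariates in randomized experiments with the Gram–Schmidt walk design. *J. Amer. Statist. Assoc.* 119.

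Hou, Y. and Li, Z. (2026). Minimax rates for pointwise CATE estimation: the role of design smoothness. arXiv:2610.18623.

Hütter, J.-C. and Rigollet, P. (2016). Optimal rates for total variation denoising. *COLT*.

Kahane, J.-P. (1985). Sur le chaos multiplicatif. *Ann. Sci. Math. Québec* 9.

Kennedy, E. H. (2023). Towards optimal doubly robust estimation of heterogeneous causal effects. *Electron. J. Stat.* 17.

Kennedy, E. H., Balakrishnan, S., Robins, J. M. and Wasserman, L. (2024). Minimax rates for heterogeneous causal effect estimation. *Ann. Statist.* 52.

Kuelbs, J. and Li, W. V. (1993). Metric entropy and the small ball problem for Gaussian measures. *J. Funct. Anal.* 116.

Latała, R. and Oleszkiewicz, K. (2005). Small ball probability estimates in terms of width. *Studia Math.* 169.

Liu, S. and Neykov, M. (2026). Global minimax rates for heterogeneous treatment effect estimation. arXiv:2610.37496.

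Lovász, L., Spencer, J. and Vesztergombi, K. (1986). Discrepancy of set-systems and matrices. *European J. Combin.* 7.

Madrid Padilla, O. H., Chen, Y., Madrid Padilla, C. M. and Ruiz, G. (2021). A causal fused lasso for interpretable heterogeneous treatment effects estimation. arXiv:2110.00901.

Mammen, E. and van de Geer, S. (1997). Locally adaptive regression splines. *Ann. Statist.* 25.

Matoušek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.*

Meir, R. and Zhang, T. (2003). Generalization error bounds for Bayesian mixture algorithms. *J. Mach. Learn. Res.* 4.

Nikolov, A. (2017). Tighter bounds for the discrepancy of boxes and polytopes. *Mathematika* 63.

Roth, K. F. (1954). On irregularities of distribution. *Mathematika* 1.

Sadhanala, V., Wang, Y.-X. and Tibshirani, R. J. (2016). Total variation classes beyond 1d: minimax rates, and the limitations of linear smoothers. *NeurIPS*.

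Talagrand, M. (1994). The small ball problem for the Brownian sheet. *Ann. Probab.* 22.

Temlyakov, V. N. (1995). An inequality for trigonometric polynomials and its application for estimating the entropy numbers. *J. Complexity* 11.
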